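\documentclass[12pt,twoside,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\cB}{\overline{B}}
\newcommand{\lk}{\leftrightarrow}
\newcommand{\klk}{\overset{k}{\leftrightarrow}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Rev}{Rev}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{defn}{Definition}

\begin{document}

\title[Percolation of random cutout sets]{Percolation and topological dimension of random cutout sets}
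\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\ge2$, the scale invariant Poissonian cutout set in $\R^d$ is either totally disconnected or has an unbounded connected component, and that the latter holds at the critical intensity. The percolation transition is therefore discontinuous, which was previously known in the plane. More generally, the topological dimension passes through all the values $d-1,\dots,0$ at distinct critical intensities, and for $k\ge1$ the $k$-dimensional structure is still present, and extends to infinity, at its critical point. The same holds for Mandelbrot's fractal percolation with any subdivision number. The results rest on a general theorem for inhomogeneous intensities on $Q$-regular metric spaces.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{cutout set} is what remains of a metric space after countably many open balls have been deleted. When the balls are random, one asks whether anything is left, how large it is, and what shape it has. The first two questions belong to the theory of random coverings \cite{Mandelbrot72,Shepp,Kahane}. Ojala, Suomala and Wu \cite{OSW} studied them for spatially inhomogeneous intensities. Exact covering criteria have recently been found by Anttila and Myllyoja \cite{AM} for arbitrary measures on the line, and by Zhou \cite{Zhou} for uniformly placed balls in tori. This paper is about the third question.

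We use the model of \cite{OSW}, but allow the space to be unbounded. Let $X$ be a complete metric space, with distance $|x-y|$, open balls $B(x,r)$ and closed balls $\cB(x,r)$. Let $\HH$ be a Borel measure which is $Q$-regular, meaning that for some $Q,c_0,C_0\in(0,\infty)$ and all $x\in X$,
\begin{equation}\label{eq:reg}
\HH(B(x,r))\le C_0r^Q\quad(r>0),\qquad \HH(B(x,r))\ge c_0r^Q\quad(0<r\le1).
\end{equation}
Closed bounded subsets of $X$ are then compact. For $\gamma\ge0$, let $\YY$ be a Poisson process on $X\times(0,1)$ with intensity $\gamma\HH(dx)\,r^{-Q-1}dr$, and put
\[
E=X\setminus\bigcup_{(x,r)\in\YY}B(x,r),\qquad
E^{<t}=X\setminus\bigcup_{(x,r)\in\YY,\ r<t}B(x,r).
\]
We write $\dim_T$ for topological dimension, with $\dim_T\varnothing=-1$, and define
\begin{equation}\label{eq:gammak}
\gamma_k=\sup\{\gamma\ge0:\PP(\dim_TE\ge k)>0\},\qquad 0\le k\le\dim_TX.
\end{equation}
Thus $\gamma_0$ is the extinction threshold studied in \cite{OSW}, and $\gamma_1$ is the intensity beyond which $E$ is totally disconnected.

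The basic case is $X=\R^d$ with Lebesgue measure, where $\gamma_0=d/\mathcal L^d(B(0,1))$; see the references in \cite{OSW}. It has a lattice counterpart, \emph{fractal percolation}. Divide each unit cube of the integer grid into $N^d$ equal closed cubes, retain each of them independently with probability $p$, and repeat inside the retained cubes. We denote the limit set in $\R^d$ by $E$ as well. Mandelbrot \cite[Chapter 23]{Mandelbrot82} discussed heuristically how such sets pass from dust to curves and sheets.

In the plane, Chayes, Chayes and Durrett \cite{CCD} proved that the transition is discontinuous. Below a critical value of $p$ the set is totally disconnected, and at the critical value it already has an unbounded component, which is unique. Broman and Camia \cite{BC10} proved the same for planar Poissonian cutouts. They also showed, for both models and in all dimensions, that nontrivial components exist at the threshold of total disconnectedness. For $d\ge3$ this leaves room for a phase in which $E$ contains continua but all its components are bounded. The planar proofs exclude such a phase by gluing crossings which have to intersect, and this is not possible in space. For the lattice model, Chayes, Chayes, Grannan and Swindle \cite{CCGS} obtained discontinuity results for box crossings by paths and sheets when $d=3$. For sufficiently large $N$, the thresholds for paths and sheets are known to differ \cite{CCGS,Orz}, and the corresponding crossing probabilities of the unit cube are known to jump \cite{BC08}. See \cite{KT} for a recent survey.

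We show that the intermediate phase does not exist in any dimension, and prove a corresponding statement for each $\gamma_k$. The following notion lets us treat all $k$ together.

\begin{defn}
Let $k\ge1$ and let $A,B,F\subset X$ be closed. A \emph{cut} between $A$ and $B$ in $F$ is a pair $(F_1,F_2)$ of closed sets with
\[
F=F_1\cup F_2,\qquad F_1\cap B=F_2\cap A=\varnothing,\qquad \dim_T(F_1\cap F_2)\le k-2.
\]
If there is no cut, we say that $A$ and $B$ are \emph{$k$-linked} in $F$ and write $A\klk B$. For compact $A$, we write $A\klk\infty$ if $A$ is $k$-linked to the complement of every open ball.
\end{defn}

Thus $A\klk\infty$ in $F$ when every bounded relatively open subset of $F$ containing $F\cap A$ has a boundary in $F$ of dimension at least $k-1$. For $k=1$, this says that $A$ meets an unbounded component of $F$.

For an inhomogeneous measure one cannot expect percolation in $X$ itself. For example, if $\gamma$ is small and $\HH$ has density one on a ball of $\R^d$ and a very large constant density elsewhere, then $E$ is bounded but may contain continua. Our general result says that percolation nevertheless appears when one zooms in at suitable points.

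\begin{theorem}\label{thm:general}
Suppose that \eqref{eq:reg} holds and $1\le k\le\dim_TX$.
\begin{enumerate}[\rm(i)]
\item For each $\gamma>0$ there is $\varepsilon=\varepsilon(\gamma,Q,c_0,C_0)>0$ with the following property. If $\PP(\dim_TE\ge k)>0$, then for all sufficiently small $t>0$,
\[
\sup_{x\in X}\PP\Big(\cB(x,t)\klk X\setminus B(x,\sqrt t)\text{ in }E^{<t}\Big)>\varepsilon.
\]
\item There is $\delta=\delta(Q,c_0,C_0)>0$ such that $\gamma_{k-1}\ge\gamma_k+\delta$.
\end{enumerate}
\end{theorem}

Our main application is the following description of the Euclidean model. In each statement the critical value itself is included.

\begin{theorem}\label{thm:balls}
Let $X=\R^d$, $d\ge2$, and let $\HH$ be Lebesgue measure.
\begin{enumerate}[\rm(i)]
\item If $\gamma>\gamma_1$, then $E$ is almost surely totally disconnected. If $\gamma\le\gamma_1$, then $E$ almost surely has an unbounded component, and with positive probability a component of $E\cap[0,1]^d$ joins two opposite faces of the cube.
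\item We have $0=\gamma_d<\gamma_{d-1}<\dots<\gamma_1<\gamma_0$. In fact, $\gamma_{k-1}\ge\gamma_k+\gamma_{d-1}$ for $1\le k\le d-1$.
\item If $1\le k\le d-1$ and $\gamma\le\gamma_k$, then $\dim_TE\ge k$ almost surely, and $[0,1]^d\klk\infty$ in $E$ with positive probability.
\item Almost surely, all components of $\R^d\setminus E$ are bounded if $\gamma\le\gamma_{d-1}$, and $\R^d\setminus E$ is connected if $\gamma>\gamma_{d-1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lattice}
For fractal percolation with any $N\ge2$ and $d\ge2$, there are numbers $N^{-d}<p_1<\dots<p_{d-1}<1$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Almost surely, $E$ is totally disconnected if $p<p_1$ and has an unbounded component if $p\ge p_1$.
\item If $p<p_k$, then $\dim_TE<k$ almost surely. If $p\ge p_k$, then $\dim_TE\ge k$ almost surely, and $[0,1]^d\klk\infty$ in $E$ with positive probability.
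\item The limit set constructed in $[0,1]^d$ separates two opposite faces of the cube with positive probability if and only if $p\ge p_{d-1}$.
\end{enumerate}
\end{theorem}

The idea behind the percolation statements is that scale invariance is incompatible with a sharp phase transition. In $\R^d$, the set $E$ is obtained from $E^{<1/8}$ by an independent thinning, yet the two sets have the same law up to a dilation. No critical point can lie between them, and sharpness leaves two options: percolation, or rapid decay of connection probabilities. Rapid decay at every scale forces total disconnectedness. We carry this out with the decision tree inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, following its use by Duminil-Copin, Raoufi and Tassion \cite{DRT1,DRT2}. The whole small scale configuration in a cell is treated as one variable, whose influence is controlled by the effect of deleting the cell. No gluing is needed.

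Section \ref{sec:aux} contains the estimates valid in general spaces and ends with the proof of Theorem \ref{thm:general}. Theorems \ref{thm:balls} and \ref{thm:lattice} are proved in Section \ref{sec:app}. A geometric lemma needed for the cube crossing is left to the Appendix.

\section{Auxiliary linking estimates}\label{sec:aux}

We fix $k\ge1$ and write $\lk$ for $\klk$. For dimension theory we refer to \cite{Engelking}. Recall that a separable metric space has dimension at most $j\ge0$ if and only if each point has arbitrarily small open neighbourhoods whose boundaries have dimension at most $j-1$. Dimension is monotone under inclusion, and by the sum theorem, a countable union of closed sets of dimension at most $j$ has dimension at most $j$.

\subsection{Linked sets}

\begin{lemma}\label{lem:link}
Let all the sets below be closed, with $F\subset W\cup W'$.
\begin{enumerate}[\rm(i)]
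\item The relation ``$A\lk B$ in $F$'' is symmetric in $A,B$ and increasing in $A,B,F$.
\item If $A_1\cup A_2\lk B$ in $F$, then $A_1\lk B$ or $A_2\lk B$ in $F$.
\item If $A\cap W'=\varnothing$ and $A\lk W'$ in $F$, then $A\lk W'$ in $F\cap W$.
\item Let $S=\{y:|x-y|=\rho\}$, $A\subset B(x,\rho)$ and $B\cap\cB(x,\rho)=\varnothing$. Suppose that $S\cap W'=\varnothing$ and that $S$ is not linked to $W'$ in $F\cap W$. Then $A\lk B$ in $F$ if and only if $A\lk B$ in $F\cap W$.
\item Let $k=1$. If $F$ is compact, then $A\lk B$ in $F$ if and only if a component of $F$ meets both sets. If $A$ is compact, then $A\lk\infty$ in $F$ if and only if an unbounded component of $F$ meets $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. For (ii), if $(F_1,F_2)$ and $(G_1,G_2)$ are cuts for $A_1$ and $A_2$, then $(F_1\cup G_1,F_2\cap G_2)$ is a cut for $A_1\cup A_2$ by the sum theorem. For (iii), a cut $(F_1,F_2)$ in $F\cap W$ gives the cut $(F_1,F_2\cup(F\cap W'))$ in $F$.

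In (iv), part (iii) provides a cut $(G_1,G_2)$ between $S$ and $W'$ in $F$. Then $G_1\subset F\cap W$, and $G_2$ is the union of the disjoint closed sets $J_1=G_2\cap\cB(x,\rho)$ and $J_2=G_2\setminus B(x,\rho)$. If $A$ and $B$ are not linked in $F\cap W$, there is a cut $(H_1,H_2)$ between them in $G_1$. Since
\[
(H_1\cup J_1)\cap(H_2\cup J_2)\subset(H_1\cap H_2)\cup(G_1\cap G_2),
\]
the pair $(H_1\cup J_1,H_2\cup J_2)$ is a cut in $F$. The other implication follows from (i).

Part (v) holds because a compact component of a locally compact metric space has a neighbourhood base of compact open sets.
\end{proof}

By (iii), the linking events below depend only on a compact part of the random set. The compact sets of dimension at most $k-2$ form a Borel family, so the existence of a cut is an analytic condition. Our events are therefore universally measurable, and we work with completed measures.

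\subsection{A gap for linking probabilities}

We first isolate the structure common to the Poissonian and lattice models.

\begin{defn}
Let $b\ge2$, $M\ge1$, $0<\tau<1$ and $a_n=a_0b^{-n}$. Random closed sets $E=E^{(0)}\subset E^{(1)}\subset\cdots$ form a \emph{cutout scheme} if the following hold for each $n\ge1$.
\begin{enumerate}[(C1)]
\item Every closed ball of radius $a_{n-1}$ is covered by at most $M$ closed balls of radius $a_n$ centred in it.
\item We have $E^{(n)}=\Phi(\xi)$. Here $\xi=(\xi_z)_{z\in Z}$ is a family of independent random elements of standard Borel spaces, $Z\subset X$ has finitely many points in each bounded set, and $\Phi$ is a Borel map into the closed sets. Whether $y\in\Phi(\omega)$ depends only on the $\omega_z$ with $|y-z|<a_n$.
\item Each coordinate has a value $\dagger$ such that replacing $\omega_z$ by $\dagger$ can only decrease $\Phi(\omega)$. Let $\xi^s$ be obtained from $\xi$ by making this replacement at each $z$ independently with probability $s$. Then there is a coupling in which $E^{(n-1)}\subset\Phi(\xi^\tau)$.
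\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:scheme}
For $\gamma>0$, the sets $E^{(n)}=E^{<8^{-n}}$ form a cutout scheme with $a_n=2\cdot8^{-n}$, and with $M$ and $\tau$ depending only on $\gamma,Q,c_0,C_0$.
\end{lemma}

\begin{proof}
Property (C1) follows from \eqref{eq:reg}. Put $u=8^{-n}$, let $Z$ be a maximal $u$-separated set, and partition $X$ into Borel sets $C_z$ with $B(z,u/2)\subset C_z\subset B(z,u)$. The coordinate at $z$ ranges over the closed sets containing $\dagger=X\setminus B(z,2u)$. Let $\xi_z$ be the complement of the balls given by $\YY\cap(C_z\times(0,u))$, and let $\Phi(\omega)=\bigcap_z\omega_z$. This gives (C2).

A point of $\YY$ in $C_z\times[3u,8u)$ deletes all of $B(z,2u)$ from $E^{(n-1)}$. The events that such a point exists are independent of each other and of $\xi$, and each has probability at least
\[
\tau=1-\exp\big(-\gamma c_02^{-Q}(3^{-Q}-8^{-Q})/Q\big).
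\]
This gives (C3).
\end{proof}

We recall the inequality of \cite{OSSS}. Let $f$ be a $\{0,1\}$-valued function of finitely many independent coordinates $\omega_z$. Consider an algorithm that reveals coordinates one at a time, choosing each on the basis of the values already seen, and stops only when these values determine $f$. Let $\Rev_z$ be the probability that $z$ is revealed, and $\Inf_z$ the probability that resampling $\omega_z$ changes $f$. Then
\begin{equation}\label{eq:osss}
\Var f\le\sum_z\Rev_z\Inf_z.
\end{equation}
The usual proof applies to arbitrary coordinate spaces. Let $z_1,\dots,z_T$ be the coordinates revealed on $\omega$, and let $\omega^i$ agree with $\omega$ at $z_{i+1},\dots,z_T$ and with an independent copy $\omega'$ elsewhere. Then $f(\omega^0)=f(\omega)$ and $\omega^T=\omega'$. Given the first $i-1$ revealed values, on the event $T\ge i$, the pair $(\omega^{i-1},\omega^i)$ is distributed as a sample and its resampling at $z_i$. Summing over $i$ bounds $\PP(f(\omega)\ne f(\omega'))=2\Var f$ by the right side of \eqref{eq:osss}.

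For a cutout scheme and $R>a_n$, define
\[
\Theta_n(R)=\sup_{x\in X}\PP\big(\cB(x,a_n)\lk X\setminus B(x,R)\text{ in }E^{(n)}\big).
\]
This is a nonincreasing function of $R$.

\begin{lemma}\label{lem:step}
Let $n\ge1$ and $R>a_n$.
\begin{enumerate}[\rm(i)]
\item $\Theta_{n-1}(R+a_{n-1})\le M\Theta_n(R)$.
\item If $m\ge2$ is an integer, $\Theta_n(R)\le1/m$ and $R'\ge2mR$, then
\[
\Theta_{n-1}(R'+a_{n-1})\le Me^{-\tau m/8}\,\Theta_n(R').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a=a_n$. By (C1) and Lemma \ref{lem:link}(i),(ii), for every $r>a$,
\begin{equation}\label{eq:coarse}
\Theta_{n-1}(r+a_{n-1})\le M\sup_{x}\PP\big(\cB(x,a)\lk X\setminus B(x,r)\text{ in }E^{(n-1)}\big).
\end{equation}
Since $E^{(n-1)}\subset E^{(n)}$, this proves (i).

For (ii), fix $x$ and let $f(\omega)$ be the indicator that $\cB(x,a)\lk X\setminus B(x,R')$ in $\Phi(\omega)$. By Lemma \ref{lem:link}(iii), we may replace $\Phi(\omega)$ by $F=\Phi(\omega)\cap\cB(x,R')$. So $f$ depends only on the coordinates in the finite set $Z'=Z\cap B(x,R'+a)$. Put $g(s)=\mathbb Ef(\xi^s)$, and note that
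\[
g(s)\le g(0)\le\Theta_n(R')\le\tfrac12.
\]
By (C3) and \eqref{eq:coarse}, it suffices to prove $g(\tau)\le e^{-\tau m/8}g(0)$.

Fix $0<s<1$ and take $\omega=\xi^s$. Let $\pi_z$ be the probability that $f(\omega)=1$ and that $f$ becomes $0$ when $\omega_z$ is replaced by $\dagger$. Differentiating the product measure gives
\begin{equation}\label{eq:russo}
-g'(s)=\frac1{1-s}\sum_{z\in Z'}\pi_z\ge\sum_{z\in Z'}\pi_z.
\end{equation}
If two values of $\omega_z$ give different values of $f$, then the value $\dagger$ gives $f=0$, by (C3). Hence
\begin{equation}\label{eq:inf}
\Inf_z\le2\pi_z.
\end{equation}

For $1\le j\le m$, let $S_j=\{y:|x-y|=(2j-1)R\}$. We define an algorithm which explores from $S_j$. When the set of revealed coordinates is $I$, put
\[
W=X\setminus\bigcup_{z\in Z'\setminus I}B(z,a),\qquad W'=\bigcup_{z\in Z'\setminus I}\cB(z,a).
\]
By (C2), the set $F\cap W$ is known. If there is $z\in Z'\setminus I$ such that $\cB(z,a)$ meets $S_j$ or is linked to $S_j$ in $F\cap W$, reveal the first such $z$ in a fixed order. Otherwise stop. When the algorithm stops, $S_j\cap W'=\varnothing$, and $S_j$ is not linked to $W'$ in $F\cap W$ by Lemma \ref{lem:link}(ii). By Lemma \ref{lem:link}(iv), the revealed values determine $f$.

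Fix $z$. For all but at most one $j$, we have $S_j\subset X\setminus B(z,R)$. For these $j$, the coordinate $z$ can be revealed only if $\cB(z,a)\lk X\setminus B(z,R)$ in $\Phi(\xi^s)\subset E^{(n)}$. The average of $\Rev_z$ over the $m$ algorithms is therefore at most $1/m+\Theta_n(R)\le2/m$. Averaging \eqref{eq:osss} and using \eqref{eq:russo} and \eqref{eq:inf}, we get
\[
\tfrac12g(s)\le g(s)(1-g(s))\le-\frac4m\,g'(s).
\]
Thus $e^{ms/8}g(s)$ is nonincreasing, as required.
\end{proof}

Part (ii) of the lemma enlarges the radius by a factor $2m$. The next proof pays this factor once for a whole block of scales, so that the ratio of the radius to the scale decreases.

\begin{prop}\label{prop:gap}
There is $\varepsilon_0=\varepsilon_0(b,M,\tau)>0$ such that every cutout scheme with $\PP(\dim_TE\ge k)>0$ satisfies $\Theta_n(b^{n/2}a_n)>\varepsilon_0$ for all large $n$.
\end{prop}

\begin{proof}
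Choose integers $m\ge2$ and $h\ge1$ with $Me^{-\tau m/8}\le\frac12$ and $b^h\ge(2m)^3$. Put $\varepsilon_0=M^{-h}/m$ and $q=b^{-2h/3}\le\frac1{16}$. We claim that if $n\ge h$, $L>1$ and $\Theta_n(La_n)\le\varepsilon_0$, then
\begin{equation}\label{eq:block}
\Theta_{n-h}\big((qL+5m)a_{n-h}\big)\le\tfrac12\Theta_n(La_n).
\end{equation}
Let $\sigma_i=a_{n-1}+\dots+a_{n-i}$, so that $\sigma_0=0$ and $\sigma_h\le2a_{n-h}$. Let $R=La_n+2a_{n-h}$. For $0\le i<h$, Lemma \ref{lem:step}(i) gives
\[
\Theta_{n-i}(R)\le\Theta_{n-i}(La_n+\sigma_i)\le M^i\varepsilon_0\le1/m.
\]
Lemma \ref{lem:step}(ii) therefore yields
\[
\Theta_{n-i-1}(2mR+\sigma_{i+1})\le\tfrac12\Theta_{n-i}(2mR+\sigma_i),\qquad0\le i<h.
\]
Since $La_n\le2mR$ and $2mR+\sigma_h\le(qL+5m)a_{n-h}$, this proves \eqref{eq:block}.

Suppose that $\Theta_n(b^{n/2}a_n)\le\varepsilon_0$ for infinitely many $n$. We may take these $n$ in one residue class modulo $h$. Fix $\ell\ge0$ in the same class. Iterating \eqref{eq:block} gives
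\[
\Theta_\ell\big((b^{n/2-2(n-\ell)/3}+6m)a_\ell\big)\le2^{-(n-\ell)/h}.
\]
Letting $n\to\infty$, we find $\Theta_\ell(7ma_\ell)=0$.

Recall that $E\subset E^{(\ell)}$. So almost surely, for all such $\ell$ and all $x$ in a countable dense set, there is a cut $(F_1,F_2)$ in $E$ between $\cB(x,a_\ell)$ and $X\setminus B(x,7ma_\ell)$. The relatively open set $E\setminus F_2$ contains $E\cap\cB(x,a_\ell)$, lies in $B(x,7ma_\ell)$, and has its relative boundary in $F_1\cap F_2$. Hence $\dim_TE\le k-1$ almost surely, contrary to the assumption.
\end{proof}

\subsection{Small intensities}

We return to the Poissonian model. For a given closed ball, there is a positive probability that no ball of $\YY$ with radius at least $t$ meets it, and this event is independent of $E^{<t}$. By the sum theorem, for every $j\ge-1$,
\begin{equation}\label{eq:transfer}
\dim_TE\le j\text{ a.s.}\quad\Longrightarrow\quad\dim_TE^{<t}\le j\text{ for all $t>0$, a.s.}
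\end{equation}

Call an intensity \emph{separating} if, almost surely, the open sets $V$ such that $\partial V\subset E^{<t}$ for some $t>0$ form a base for the topology of $X$. On that event,
\begin{equation}\label{eq:drop}
\dim_TF\le1+\sup_{t>0}\dim_T(F\cap E^{<t})\qquad\text{for every }F\subset X.
\end{equation}
The following lemma adapts a recursion of Gou\'er\'e \cite{Gouere}.

\begin{lemma}\label{lem:small}
There is a separating intensity $\delta=\delta(Q,c_0,C_0)>0$.
\end{lemma}

\begin{proof}
A \emph{chain} is a finite sequence of balls of $\YY$ in which consecutive balls intersect. Fix $0<\eta<t\le1$. For $r\le1$, let $H(x,r)$ be the event that some chain with radii in $[\eta,\min\{r,t\})$ starts with a ball meeting $\cB(x,r)$ and ends with a ball not contained in $B(x,5r)$. We stop the chain at the first ball of the latter kind. All its centres then lie in $B(x,6r)$. Put $\pi(r)=\sup_x\PP(H(x,r))$.

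Let $10r\le1$, and take a stopped chain realising $H(x,10r)$. It can use a ball of radius at least $r$ only if $r<t$, and the probability that $B(x,60r)$ contains the centre of such a ball is at most $\gamma C_060^Q/Q$. If it uses no such ball, it meets both $\cB(x,10r)$ and $B(x,52r)\setminus B(x,50r)$. Fix maximal $r$-separated subsets of these two sets; their sizes are bounded by \eqref{eq:reg}. Then $H(y,r)$ and $H(y',r)$ occur for some $y$ in the first subset and $y'$ in the second. These events are independent, as $|y-y'|\ge40r$. Thus, for some $C=C(Q,c_0,C_0)\ge1$,
\[
\pi(10r)\le C\pi(r)^2+C\gamma\mathbf 1_{\{r<t\}}.
\]
Take $\gamma=\delta=1/(4C^2)$. Since $\pi(r)=0$ for $r\le\eta$, induction gives $C\pi(r)\le\frac12$ for all $r\le1$. It follows that $C\pi(10^jt)\le2^{-2^j}$ whenever $10^jt\le1$. Chains are finite, so this bound persists as $\eta\downarrow0$.

Now fix $x$ and $r\le1$, take $t=10^{-j}r$, and let $j\to\infty$. Almost surely there is $t>0$ such that no chain with radii less than $t$ meets $B(x,r)$ and leaves $B(x,5r)$. Let $V$ be the union of $B(x,r)$ and all chains with radii less than $t$ that meet it. Then $B(x,r)\subset V\subset B(x,5r)$. A ball of $\YY$ with radius less than $t$ that meets $V$ is contained in $V$, so $\partial V\subset E^{<t}$. Letting $x$ and $r$ range over countable dense sets finishes the proof.
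\end{proof}

\begin{lemma}\label{lem:strict}
If $\delta$ is separating and $1\le k\le\dim_TX$, then $\gamma_{k-1}\ge\gamma_k+\delta$.
\end{lemma}

\begin{proof}
Let $\gamma\ge0$ satisfy $\gamma+\delta>\gamma_{k-1}$, and let $E$ and $G$ be independent cutout sets with intensities $\gamma$ and $\delta$. Their superposition has intensity $\gamma+\delta$. By \eqref{eq:transfer}, almost surely $\dim_T(E^{<t}\cap G^{<t})\le k-2$ for all $t$. Applying \eqref{eq:drop} to $G$, with $F=E$, gives $\dim_TE\le k-1$ almost surely. So every $\gamma$ in the nonempty set defining $\gamma_k$ satisfies $\gamma+\delta\le\gamma_{k-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Part (ii) follows from Lemmas \ref{lem:small} and \ref{lem:strict}. For (i), let $t$ be small and choose $n$ with $8^{-n-1}<t\le8^{-n}$. In the scheme of Lemma \ref{lem:scheme}, we have $E^{(n)}\subset E^{<t}$, $a_n<16t$ and $8^{n/2}a_n\ge2\sqrt t$. Proposition \ref{prop:gap} gives a point $y$ with
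\[
\PP\big(\cB(y,16t)\lk X\setminus B(y,2\sqrt t)\text{ in }E^{<t}\big)>\varepsilon_0.
\]
Cover $\cB(y,16t)$ by at most $M'=M'(Q,c_0,C_0)$ closed balls of radius $t$ centred in it. If $16t\le\sqrt t$, Lemma \ref{lem:link}(ii) gives the claim with $\varepsilon=\varepsilon_0/M'$.
\end{proof}

For subsets of Euclidean space, such as self-conformal sets, the theorem produces an unbounded component in a blow-up of the measure.

\begin{cor}
Suppose that $X\subset\R^d$, $\gamma>0$, and $E$ fails to be totally disconnected with positive probability. Then there are $x_j\in X$ and $t_j\downarrow0$ such that the measures $\HH_j=t_j^{-Q}\HH(x_j+t_j\,\cdot\,)$ converge vaguely to a $Q$-regular measure $\HH_\infty$ whose cutout set, with the same $\gamma$, has an unbounded component with positive probability.
\end{cor}

\begin{proof}
Take $t_j\downarrow0$ and points $x_j$ given by Theorem \ref{thm:general}(i) with $k=1$. By \eqref{eq:reg}, a subsequence of $\HH_j$ converges to a measure $\HH_\infty$ which is $Q$-regular on its support. This support contains all limit points of sequences $y_j\in\operatorname{supp}\HH_j$. The rescaled set $E^{<t_j}$ is the cutout set for $\HH_j$. The associated Poisson processes converge in law, and by Skorokhod's theorem we may assume that they converge almost surely.

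Fix $L>1$. By Lemma \ref{lem:link}(iii),(v), with probability at least $\varepsilon$, infinitely many of these cutout sets contain a continuum in $\cB(0,L)$ joining $\cB(0,1)$ to $\partial B(0,L)$. A Hausdorff limit of such continua lies in $\operatorname{supp}\HH_\infty$. It misses every ball of the limit process, since that ball is open and is a limit of deleted balls. Let $L\to\infty$ and apply Lemma \ref{lem:link}(v).
\end{proof}

\section{Application to Euclidean cutouts and fractal percolation}\label{sec:app}

We treat the two models together, with $\gamma>0$. For balls, take the scheme of Lemma \ref{lem:scheme}, so that $b=8$. Generation $n\ge1$ consists of the balls with radii in $[8^{-n},8^{1-n})$.

For fractal percolation, put $p=e^{-\gamma}$ and $b=N$, and define $\gamma_k$ by \eqref{eq:gammak}. Thus $e^{-\gamma_0}=N^{-d}$, by the extinction criterion for branching processes. Generation $n$ consists of the grid cubes of side $N^{-n}$, and we decide independently for every cube of generation $n\ge1$ whether it is retained. Let $E^{(n)}$ be the set of points lying in a nested sequence of retained cubes of generations $n+1,n+2,\dots$. This is a cutout scheme with $a_n=\sqrt d\,N^{-n}$ and $\tau=1-p$. Indeed, let $Z$ be the set of centres of the cubes of generation $n$, and let the coordinate at $z$ range over the compact subsets of the corresponding cube. Take for $\xi_z$ the limit set constructed inside that cube, and put $\Phi(\omega)=\bigcup_z\omega_z$ and $\dagger=\varnothing$.

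Both models have the following properties.
\begin{enumerate}[(E1)]
\item The law of $E$ is invariant under integer translations and signed permutations of the coordinates, and $E^{(n)}$ has the law of $b^{-n}E$. The set $E$ decreases stochastically with $\gamma$. A fixed point almost surely lies outside $E^{(n)}$.
\item The traces of $E^{(n)}$ on sets at mutual distance greater than $2\sqrt d$ are independent. In particular, $E$ is ergodic under integer translations, and $\dim_TE$ is almost surely constant.
\item The closed sets $E_{(n)}$ left after the first $n$ generations decrease to $E$. The law of $E_{(n)}\cap[0,1]^d$ is continuous in $\gamma$ in total variation.
\end{enumerate}

We shall use the following Peierls estimate twice. Suppose that each unit grid cube is declared \emph{bad} with probability at most $\eta$, according to the trace of a fixed $E^{(n)}$ on the concentric cube of side $3$. Call two cubes \emph{neighbours} if their distance is at most $4$. For some $C=C(d)$, there are at most $C^\ell$ self-avoiding paths of $\ell$ cubes from a given cube. By (E2), each such path contains at least $\ell/C$ cubes whose states are independent. We fix $\eta=\eta(d)>0$ with $C\eta^{1/C}\le\frac12$. Then
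\begin{equation}\label{eq:peierls}
\PP(\text{a given cube starts a self-avoiding path of $\ell$ bad cubes})\le2^{-\ell}.
\end{equation}

The next proposition is due to Broman and Camia \cite{BC10} when $k=1$. For general $k$ we borrow the merging of coloured covers from the union theorem for asymptotic dimension \cite{BD}.

\begin{prop}\label{prop:open}
For each $k\ge1$, the set of $\gamma>0$ for which $\dim_TE\le k-1$ almost surely is open.
\end{prop}

\begin{proof}
Say that a compact set $Y$ has \emph{type} $(r,s)$ if it is a finite union of compact pieces of diameter less than $s$, coloured with $k$ colours so that distinct pieces of the same colour are at distance greater than $r$. By the characterisation of dimension through coloured covers \cite{Ostrand,Engelking}, $\dim_TY\le k-1$ if and only if for each $s>0$ there is $r>0$ such that $Y$ has type $(r,s)$.

We need two observations. First, the type passes to compact subsets and to sufficiently small closed neighbourhoods. Hence the event that $E\cap[0,1]^d$ has type $(r,s)$ is the increasing union of the same events for $E_{(n)}$. By (E3), its probability is lower semicontinuous in $\gamma$. Second,
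\begin{equation}\label{eq:union}
\begin{gathered}
\text{if $Y$ has type $(r,s)$ and $Y'$ has type $(s+2r,s')$,}\\
\text{then $Y\cup Y'$ has type $(r,s'+2s+2r)$.}
\end{gathered}
\end{equation}
Indeed, a piece of $Y$ is within distance $r$ of at most one piece of $Y'$ of the same colour. Merge it with that piece if there is one, and leave it alone otherwise. The resulting pieces have the required diameters and distances.

Suppose now that $\dim_TE\le k-1$ almost surely at $\gamma$. Put $J=2^d$ and $s_1=1$. For $i=1,\dots,J$, choose $0<r_i<s_i$ with
\[
\PP\big(E\cap[0,1]^d\text{ has type }(r_i,s_i)\big)>1-\eta,
\]
and set $s_{i+1}=r_i/10$. These $J$ inequalities remain true for all $\gamma'$ near $\gamma$. We work at such a $\gamma'$ from now on.

Divide the unit grid cubes into $J$ classes by the parities of their coordinates. Distinct cubes in one class are at distance at least $1$. Call a cube $P$ of class $i$ good if $E\cap P$ has type $(r_i,s_i)$, and bad otherwise. Let $L$ be a positive integer, and let $Y_i$ be the part of $E$ in the good cubes of class $i$ inside $[0,L]^d$. It has type $(r_i,s_i)$. By \eqref{eq:union} and downward induction on $i$, the set $Y_i\cup\dots\cup Y_J$ has type $(r_J,2s_i)$. The induction step uses
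\[
2s_{i+1}+2r_J\le r_i,\qquad s_i+4s_{i+1}+2r_J\le2s_i\qquad(i<J).
\]
So the part of $E$ in all good cubes inside $[0,L]^d$ has type $(r_J,2)$.

By \eqref{eq:peierls}, with probability tending to one as $L\to\infty$, every cluster of neighbouring bad cubes inside $[0,L]^d$ has diameter less than $\sqrt L$. The part of $E$ in these cubes then has type $(4,\sqrt L)$, using one colour. By \eqref{eq:union}, $E\cap[0,L]^d$ has type $(r_J,\sqrt L+6)$.

Take $L=b^n$ and rescale. With probability tending to one, $E^{(n)}\cap[0,1]^d$, and hence its subset $E\cap[0,1]^d$, has type $(r_J/L,(\sqrt L+6)/L)$. Almost surely this happens for infinitely many $n$, so $\dim_T(E\cap[0,1]^d)\le k-1$. The sum theorem completes the proof.
\end{proof}

We next consider the complements $U_n=\R^d\setminus E^{(n)}$, which are open and decrease with $n$. Paths in these sets can be glued, because every fixed point is almost surely an interior point.

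\begin{prop}\label{prop:holes}
For each $\gamma>0$, one of the following holds almost surely.
\begin{enumerate}[\rm(a)]
\item All components of $U_0$ are bounded. For each bounded set, the supremum of the diameters of the components of $U_n$ meeting it tends to zero.
\item For every connected open set $D\subset\R^d$, the set $D\setminus E$ is connected.
\end{enumerate}
In case {\rm(a)}, $\dim_TE=d-1$. In case {\rm(b)}, $\dim_TE\le d-2$.
\end{prop}

\begin{proof}
Let $H_n$ be the event that a path in $U_n\cap[-1,2]^d$ joins $[0,1]^d$ to $\partial[-1,2]^d$. These events decrease.

Suppose first that $\PP(H_n)<\eta$ for some $n$. Call a unit cube bad if the corresponding translate of $H_n$ occurs. A path in $U_n$ of diameter greater than $3\sqrt d$ meets only bad cubes. By \eqref{eq:peierls} and scaling, there are $c,C>0$ such that, for all $L>0$,
\[
\PP(\text{a component of $U_0$ of diameter greater than $L$ meets }[0,1]^d)\le Ce^{-cL}.
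\]
So the components of $U_0$ are bounded. Moreover, a component of $U_j$ of diameter greater than $r$ meets $[0,1]^d$ with probability at most $Cb^{jd}\exp(-crb^j)$, which tends to zero as $j\to\infty$. This gives (a).

Otherwise $\PP(\bigcap_nH_n)>0$. Cover $[0,1]^d$ and $\partial[-1,2]^d$ by finitely many small open balls. With positive probability, some fixed pair of balls, one from each cover, is joined in $U_n\cap[-1,2]^d$ for all $n$. This is a tail event of the independent generations, so it has probability one. Letting the radii tend to zero and using compactness, we obtain deterministic points $x\ne y$ with the following property. For each $n$, almost surely, any neighbourhoods of $x$ and $y$ are joined by a path in $U_n$ of diameter at most $3\sqrt d$.

Let $g$ be a signed permutation, $j\ge0$ and $u\in\Z[1/b]^d$. For large $n$, the set $u+b^{-j}gU_n$ has the law of $U_{n+j}$. The property therefore holds for the points $u+b^{-j}gx$ and $u+b^{-j}gy$, with paths of diameter at most $3\sqrt d\,b^{-j}$. By density it holds for every $u\in\R^d$. Put $v=y-x$. Since fixed points almost surely lie in the open set $U_0$, each $w\in\R^d$ is almost surely joined to $w+b^{-j}gv$ by a path in $U_0$ of diameter at most $4\sqrt d\,b^{-j}$.

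Assume, as we may, that $v_1\ne0$. Each vector $2v_1e_i$ is a sum of two vectors of the form $gv$. So almost surely, for every $j$, all adjacent points of the lattice $2v_1b^{-j}\Z^d$ are joined in $U_0$ by paths of diameter $O(b^{-j})$. Any two points of $D\cap U_0$ have ball neighbourhoods in $D\cap U_0$. For large $j$, these balls are joined by lattice paths in a fixed compact subset of $D$. This gives (b).

The set $E$ has empty interior, so $\dim_TE\le d-1$. In case (a), the union of a ball $B(x,r)$ and the components of $U_n$ meeting it is an open set with boundary in $E^{(n)}$, and it lies in $B(x,2r)$ for large $n$. Such sets form a base. Hence $d\le1+\sup_n\dim_TE^{(n)}$, and $\dim_TE=d-1$ by (E1) and (E2). For case (b) we use the classical theorem that a closed $(d-1)$-dimensional subset of $\R^d$ disconnects some connected open set \cite{Alexandroff}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:balls} and \ref{thm:lattice}]
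The assertions for $\gamma=0$ follow by monotonicity, so let $\gamma>0$. In the lattice model we put $p_k=e^{-\gamma_k}$.

\emph{The thresholds are distinct.} We have $\gamma_d=0$. For balls, Theorem \ref{thm:general}(ii) gives the strict inequalities. For fractal percolation, take an independent Poisson process on $\R^d\times(0,\infty)$ with intensity $\delta\,dx\,r^{-d-1}dr$, where $\delta$ is separating. Let $G^{<t}$, $t\le1$, be the complement of its balls with radii less than $t$. Discard, in addition, a cube of generation $n$ if it contains the centre of a ball with radius in $(\sqrt d\,N^{-n},\sqrt d\,N^{1-n})$. These events are independent and have a common probability $1-e^{-\delta'}>0$. We thus obtain a fractal percolation $\widetilde E$ with parameter $\gamma+\delta'$. Each newly discarded cube lies inside the responsible ball, so
\[
E\cap G^{<t}\subset\widetilde E^{(n)}\qquad\text{if }\sqrt d\,N^{-n}\le t.
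\]
By \eqref{eq:drop}, (E1) and (E2), $\dim_TE\le1+\dim_T\widetilde E$ almost surely. This argument also applies when $\gamma=0$. Hence $\gamma_{k-1}\ge\gamma_k+\delta'$ for $1\le k\le d$.

\emph{Linking to infinity.} Let $1\le k\le d-1$. If $\gamma>\gamma_k$, then $\dim_TE<k$ almost surely by definition. For $k=1$ this means that $E$ is totally disconnected. Since $\gamma_k>0$, Proposition \ref{prop:open} and (E2) show that $\dim_TE\ge k$ almost surely for all $\gamma\le\gamma_k$. For these $\gamma$, Proposition \ref{prop:gap} and (E1) give, for every large $n$, a point $x_n\in[0,1]^d$ with
\[
\PP\big(\cB(x_n,a_0)\lk\R^d\setminus B(x_n,b^{n/2}a_0)\text{ in }E\big)>\varepsilon_0.
\]
By monotonicity, $\cB(0,a_0+\sqrt d)\lk\infty$ with probability at least $\varepsilon_0$. Cover this ball by finitely many unit grid cubes. Lemma \ref{lem:link}(ii) and translation invariance give $\PP([0,1]^d\lk\infty)>0$. For $k=1$, Lemma \ref{lem:link}(v) and ergodicity give an unbounded component almost surely.

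\emph{The complement.} We have seen that $\dim_TE=d-1$ exactly when $\gamma\le\gamma_{d-1}$. So alternative (a) of Proposition \ref{prop:holes} holds for $\gamma\le\gamma_{d-1}$, and (b) holds otherwise. This proves Theorem \ref{thm:balls}(iv). The base constructed in case (a) shows that $\gamma_{d-1}$ is a separating intensity for balls. Lemma \ref{lem:strict} now gives $\gamma_{k-1}\ge\gamma_k+\gamma_{d-1}$.

\emph{Sheets.} Let $K$ be the limit set of fractal percolation in $[0,1]^d$. In case (b), $(0,1)^d\setminus K$ is connected and the centres of the faces almost surely lie outside $K$. Thus $K$ separates no pair of opposite faces. In case (a), choose $n$ so that, with positive probability, no path in $U_n$ of diameter at least $\frac12$ meets the cube. Independently of this, with positive probability, all cubes of the first $n$ generations in $[0,1]^d$ are retained. On both events, $K$ and $E^{(n)}$ agree in $(0,1)^d$. A path in $[0,1]^d\setminus K$ between opposite faces could be pushed slightly into the open cube, giving a path in $U_n$ of diameter greater than $\frac12$. So there is no such path. This proves Theorem \ref{thm:lattice}(iii).

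\emph{Crossing the cube.} Finally, consider balls with $\gamma\le\gamma_1$. As in the proof of \eqref{eq:transfer}, it suffices to show that some $E^{<t}$ crosses the cube with positive probability. If $d=2$, this follows from alternative (a) and planar duality. Let $d\ge3$. Almost surely $E$ contains a nontrivial continuum. By Lemma \ref{lem:width}, there are a continuum $K\subset E$ and a similarity $T$ such that
\[
TK\subset\R\times(0,1)^{d-1},\qquad TK\text{ meets both }\{x_1<0\}\text{ and }\{x_1>1\}.
\]
These conditions are open in $T$, so $T$ can be chosen from a fixed countable set. A subcontinuum of $TK$ crosses the cube. Hence, for some deterministic $T$, the set $TE$ crosses the cube with positive probability. If $T$ has ratio $t$, then $TE$ can be coupled to lie in $E^{<\min\{t,1\}}$. This completes the proof.
\end{proof}

\begin{remarks}
(i) If $d\ge3$ and $\gamma_{d-1}<\gamma\le\gamma_1$, then both $E$ and its complement have unbounded components. This interval is nonempty in both models, and for every $N$.

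(ii) Theorem \ref{thm:general}(i) also applies to the Heisenberg group, or any Carnot group, with a left invariant homogeneous metric and Haar measure. Translations and dilations then show that if $E$ fails to be totally disconnected with positive probability, it has an unbounded component with positive probability.

(iii) Several questions are not settled here for $d\ge3$. We do not prove that the unbounded component is unique, or that it contains arcs. For fractal percolation it is conjectured \cite{BCJM} that $p_1$ is also the threshold for crossing the unit cube by a continuum. Theorem \ref{thm:balls}(i) proves the analogous statement for balls, but that step uses arbitrary rotations and does not carry over to the lattice.
\end{remarks}

\appendix
\section{}

We prove the geometric fact used for the cube crossing. For a compact set $K\subset\R^d$ and a unit vector $e$, let $w_K(e)=\max_{x,y\in K}\langle x-y,e\rangle$ be the width of $K$ in direction $e$.

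\begin{lemma}\label{lem:width}
Let $d\ge3$. Every nontrivial continuum $K\subset\R^d$ contains a continuum $K'$ such that, for some orthonormal basis $e_1,\dots,e_d$,
\[
w_{K'}(e_1)>w_{K'}(e_j),\qquad j=2,\dots,d.
\]
\end{lemma}

\begin{proof}
Let $\ell=\diam K$, and let $D$ be the nonempty compact set of unit vectors $e$ with $w_K(e)=\ell$. For $e\in D$ there is $u(e)\in K$ with $u(e)+\ell e\in K$. This point is unique. Indeed, two distinct choices $u,u'$ would give
\[
|u+\ell e-u'|^2+|u'+\ell e-u|^2=2\ell^2+2|u-u'|^2>2\ell^2.
\]
By compactness, $e\mapsto u(e)$ is continuous on $D$.

Suppose that $D$ contains an arc. Along it, $u(e)$ and $u(e)+\ell e$ are not both constant, so $K$ contains a nonconstant path $\sigma$. Choose a shortest parameter interval $[s,t]$ whose image $K'$ has the same diameter as the whole path. This diameter is attained only by the pair $\sigma(s),\sigma(t)$. Any orthonormal basis with $e_1$ parallel to $\sigma(t)-\sigma(s)$ will do.

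If $D$ contains no arc, take $K'=K$ and any $e_1\in D$. The unit sphere of $e_1^\perp$ has dimension $d-2\ge1$, so its intersection with $D$ is closed and nowhere dense in it. For each $j\ge2$, the orthonormal bases $(e_2,\dots,e_d)$ of $e_1^\perp$ with $e_j\in D$ therefore form a closed nowhere dense set. Choose a basis outside these $d-1$ sets.
\end{proof}

\end{document}
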